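\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\def\IR{\mathbb R}\def\IS{\mathbb S}\def\IK{\mathbb K}
\def\IC{\mathbb C}\def\ID{\mathbb D}
\def\mA{\mathcal A}\def\mE{\mathcal E}
\def\zbar{{\overline z}}\def\wbar{{\overline w}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\epf}{\hfill$\Box$\bigskip}

\title{The Schoen problem for $L^p$ and exponential mean distortion.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every quasisymmetric homeomorphism of the circle extends to a quasiconformal diffeomorphism of the hyperbolic plane which minimises the $L^p$ mean distortion, $1<p<\infty$, on every compact set. The case $p=1$ is the Schoen conjecture, proved by Markovic. The result also holds for exponential mean distortion, and on every hyperbolic Riemann surface. The maximal dilatation of any such extension is at most a constant times the square of the least possible, and the exponent two is sharp. In contrast with the harmonic case, uniqueness fails for large $p$. As an application we find the sharp large-scale comparison between the Teichm\"uller metric of a surface and that of universal Teichm\"uller space.
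\end{abstract}

\section{Introduction}
Ahlfors' proof of Teichm\"uller's theorem \cite{Ah} begins by minimising the $L^p$ norm of the distortion with respect to hyperbolic area. These problems join two classical theories: at $p=\infty$ the minimisers are Teichm\"uller mappings, and at $p=1$ their inverses are harmonic \cite{AIMO}. In \cite[\S4]{MY1} Martin and Yao use a Radon-Riesz property to find critical points of the related exponential problem, for boundary values which are automorphic under a cocompact Fuchsian group. They have since shown that between surfaces of finite area the exponential and $L^p$ minimisers are unique and are diffeomorphisms \cite{MY2,MY3}. They have also treated related functionals on the hyperbolic disk, for boundary values in the integrable Teichm\"uller spaces \cite{MY4,MY5}. All these results concern mappings of finite energy.

\medskip

A general quasisymmetric mapping has no extension of finite energy, even if the integrand is normalised to vanish on conformal mappings. For $p=1$ the existence of a quasiconformal solution was conjectured by Schoen and proved by Markovic \cite{Ma}, see also \cite{BH}. Uniqueness is due to Li and Tam \cite{LT}. Those arguments use the subharmonicity of convex functions of a harmonic map, which is not available for $p>1$. Here we solve the existence problem for all $1<p<\infty$ and for all the exponential functionals, on every hyperbolic Riemann surface. We also show that the analogue of the Li-Tam theorem is false.

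\subsection{Mean distortion and locally extremal mappings}
The unit disk $\ID$ has boundary $\IS$, hyperbolic metric $\eta|dz|^2$ with $\eta=4(1-|z|^2)^{-2}$, and hyperbolic area $d\sigma$. For a homeomorphism $f$ of finite distortion \cite[Chapter 20]{AIM} we put $\mu_f=f_\zbar/f_z$, with $\mu_f=0$ where $Df=0$, and
\[
K(z,f)=\frac{1+|\mu_f|}{1-|\mu_f|},\qquad \IK(z,f)=\frac{1+|\mu_f|^2}{1-|\mu_f|^2},\qquad K(f)=\|K(\cdot,f)\|_\infty .
\]
We study $\mE_U(f)=\int_U\mA(\IK(z,f))\,d\sigma$, where $\mA\in C^\infty[1,\infty)$ satisfies
\begin{equation}\label{A}
\mA'(t)>0,\qquad t\mA''(t)\geq\delta\mA'(t)\qquad\mbox{for some }\delta>0 .
\end{equation}
The main examples are $t^p$, with $p>1$ and $\delta=p-1$, and $e^{pt}$, with $p>0$ and $\delta=p$.

A quasiconformal self-map $f$ of $\ID$ is {\em locally extremal} if $\mE_U(f)\leq\mE_U(g)$ whenever $U\Subset\ID$ and $g$ is a self-homeomorphism of finite distortion equal to $f$ outside $U$. The Ahlfors-Hopf differential of $h=f^{-1}$ is
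\begin{equation}\label{Hopf}
\Phi=\mA'(\IK(w,h))\,h_w\overline{h_\wbar}\,\eta(h).
\end{equation}

Let $\Gamma$ be a torsion-free Fuchsian group, possibly trivial. A homeomorphism of $\IS$ or of $\ID$ is {\em automorphic} if it conjugates $\Gamma$ to a group of M\"obius transformations. For a quasisymmetric $f_0:\IS\to\IS$ let $K_0(f_0)$ be the least value of $K(f)$ among its quasiconformal extensions. If $f_0$ is automorphic, let $K_\Gamma(f_0)$ be the least value among its automorphic extensions.

\subsection{Existence and uniqueness.}
\begin{theorem}\label{T1}
Let $\mA$ satisfy (\ref{A}), and let $f_0:\IS\to\IS$ be quasisymmetric and automorphic for $\Gamma$. Then $f_0$ has an automorphic locally extremal extension. Moreover, for every locally extremal extension $f$ of $f_0$,
\begin{itemize}
\item $f$ is a $C^\infty$ diffeomorphism and is bi-Lipschitz in the hyperbolic metric,
\item the differential $\Phi$ is holomorphic and $|\Phi|/\eta$ is bounded, and
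\item with $C$ depending only on $\min\{\delta,1\}$,
\begin{equation}\label{main}
K(f)\leq C\,K_0(f_0)^2 .
\end{equation}
\end{itemize}
\end{theorem}
In particular one absolute constant serves for all the $L^p$ problems with $p\geq2$.

\begin{theorem}\label{T2}
For each $K>1$ there are a quasisymmetric $f_0$ with $K_0(f_0)<K$ and a number $\delta_0$ with the following property. For every $\mA$ satisfying (\ref{A}) with $\delta\geq\delta_0$, the mapping $f_0$ has uncountably many locally extremal extensions. In particular this holds for $t^p$ and $e^{pt}$ for all large $p$.
\end{theorem}
We do not know whether uniqueness holds for $p$ close to $1$.

\medskip

The sharpness of (\ref{main}) leads to a classical question: how much larger than $K_0$ can $K_\Gamma$ be? McMullen \cite{Mc} proved that $K_0<K_\Gamma$ on closed surfaces, unless both equal $1$. The Douady-Earle extension \cite{DE} gives an exponential upper bound for $K_\Gamma$. The classical comparison of the corresponding metrics, through the Bergman projection, has the factor $3$; see \cite[\S V.4]{Le}. At large distances the best factor is $2$.

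\begin{theorem}\label{T3}
There is an absolute constant $C$ such that $K_\Gamma(f_0)\leq CK_0(f_0)^2$ for every $\Gamma$ and every automorphic quasisymmetric $f_0$. If $\ID/\Gamma$ is closed and $f_0$ is the boundary map of a lifted pseudo-Anosov homeomorphism with stretch factor $\lambda$, then the iterates of $f_0$ satisfy
\[
K_\Gamma(f_0^n)\geq\lambda^{2n},\qquad C_1^{-1}\lambda^n\leq K_0(f_0^n)\leq C_1n^{C_1}\lambda^n,
\]
with $C_1$ independent of $n\geq1$. Hence the exponent $2$ cannot be lowered, either here or in (\ref{main}), for any $\mA$.
\end{theorem}

As in \cite{Ma}, we deduce existence from an a priori estimate, but the estimate is proved differently. The real and imaginary parts of $\int\sqrt\Phi$ are harmonic in the target of $f$ and satisfy a uniformly elliptic equation in its domain. On either side, their Lipschitz constants are determined up to a bounded factor by the endpoints of their level curves. These endpoints correspond under $f_0$.

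\section{Proof of Theorem \ref{T1}.}
\subsection{The variational equations}
The ideas in this subsection are known. The regularity argument follows \cite{MY6,MY3}, and the use of the Reich-Strebel inequality \cite{RS} to prove minimality follows \cite{MM,MY7}. We give proofs in the form we need.

Write $\mu=\mu_f$ and $\tau=\log K(z,f)$, so that $\IK=\cosh\tau$, and set
\[
S=\mA'(\IK)\frac{2\overline\mu}{1-|\mu|^2},\qquad |S|=m(\tau):=\mA'(\cosh\tau)\sinh\tau .
\]
By (\ref{A}) we have $m'/m\geq\coth\tau+\delta\tanh\tau$. Thus
\begin{equation}\label{kappa}
a:=\frac{m}{m'}\leq\kappa:=\sup_{0<t<1}\frac{t}{1+\delta t^2}<1,
\end{equation}
and $\kappa$ decreases to $0$ as $\delta\to\infty$. The map $\mu\mapsto S$ is a diffeomorphism of $\ID$ onto $\IC$. So $\mA(\IK)-\mA(1)=b(S)$ for a smooth $b:\IC\to\IR$, with $b(0)=0$ and $|\nabla b|=a\leq\kappa$.

If two mappings have Beltrami coefficients $\mu$ and $\nu$ at a point, then one composed with the inverse of the other has distortion
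\begin{equation}\label{comp}
\IK=\frac{(1+|\mu|^2)(1+|\nu|^2)-4\Re(\overline\mu\nu)}{(1-|\mu|^2)(1-|\nu|^2)} .
\end{equation}
For quasiconformal $f$ and $\varphi\in C_0^\infty(\ID)$, the derivative of the energy of $f\circ({\rm id}+t\varphi)^{-1}$ at $t=0$ is therefore $2\Re\int\big(\mA(\IK)(\eta\varphi)_z-\eta S\varphi_\zbar\big)$. Hence a locally extremal mapping satisfies
\begin{equation}\label{IV}
(\eta S)_\zbar=\eta\, b(S)_z
\end{equation}
in the sense of distributions. This equation is M\"obius invariant when $\eta S$ is treated as a quadratic differential.

\begin{lemma}\label{reg}
Every solution $S\in L^2_{loc}(\ID)$ of (\ref{IV}) is smooth, and
\[
\|S\|_{C^\theta(|z|<1/8)}\leq C\|S\|_{L^2(|z|<1/4)},
\]
where $\theta>0$ and $C$ depend only on $\min\{\delta,1\}$. For fixed $\mA$, a uniformly bounded family of solutions is precompact in $C^\infty_{loc}(\ID)$.
\end{lemma}
\pf We have $S_\zbar-b(S)_z=-(\eta_\zbar/\eta)S$. Let $\chi$ be a cut-off function and $\partial^h$ a difference quotient. Put $u=\chi\partial^hS$ and $v=\chi\partial^hb(S)$. Then $|v|\leq\kappa|u|$, and the $W^{-1,s}$ norm of the compactly supported distribution $u_\zbar-v_z$ is bounded by a constant times a local $L^s$ norm of $S$. Applying the Cauchy transform gives
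\[
\|u\|_s\leq\kappa c_s\|u\|_s+C\|S\|_{L^s_{loc}},
\]
where $c_s$ is the $L^s$ norm of the Beurling transform. Since $c_2=1$ we obtain a local $W^{1,2}$ bound, and so local $L^s$ bounds for all finite $s$. Now take $s>2$ with $\kappa c_s<1$ to obtain a $W^{1,s}$ bound, and so the H\"older estimate. By the chain rule (\ref{IV}) is then a linear elliptic first order system for $S$ with H\"older coefficients. The Schauder estimates give the rest. \epf

So a quasiconformal solution $f$ of (\ref{IV}) has a smooth Beltrami coefficient and is a diffeomorphism. Normalised solutions with $K(f)\leq K$ form a compact family, for uniform convergence on $\overline\ID$ together with smooth convergence on compact sets. By M\"obius invariance each solution is hyperbolically bi-Lipschitz, and so $|\Phi|/\eta$ is bounded. For a diffeomorphism, a compactly supported variation of the target is also a variation of the domain. Hence (\ref{comp}) gives $\Re\int\Phi\varphi_\wbar=0$ for all test functions $\varphi$, and $\Phi$ is holomorphic.

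\begin{lemma}\label{min}
Let $f$ be a quasiconformal solution of (\ref{IV}) and let $g$ be a homeomorphism of finite distortion. Suppose that either
\begin{itemize}
\item $f(U)\Subset\ID$ is a disk and $g=f$ outside a compact subset of $U$, or
\item $f$ descends to a surface $U=\ID/\Gamma$ of finite area, and $g:U\to f(U)$ is homotopic to $f$.
\end{itemize}
Let $\nu$ be the Beltrami coefficient of $\xi=g\circ h$, with $\nu=\mu_h$ where $D\xi=0$. Then
\begin{equation}\label{RS}
\mE_U(g)-\mE_U(f)\geq2\int_{f(U)}\mA'(\IK(w,h))\,\eta(h)\big(|h_w|-|h_\wbar|\big)^2\frac{|\nu|^2}{1-|\nu|^2}.
\end{equation}
\end{lemma}
\pf By convexity the left side is at least $\int_U\mA'(\IK_f)(\IK_g-\IK_f)\,d\sigma$. Change variables by $h$ and use (\ref{comp}). This integral becomes the right side of (\ref{RS}) plus
\[
2\int_{f(U)}|\Phi|(D-1),\qquad D=\frac{\big|1-\nu\Phi/|\Phi|\big|^2}{1-|\nu|^2}.
\]
The Reich-Strebel inequality says that this term is nonnegative. We recall why it applies. Let $\varrho$ be the factor by which $\xi$ stretches vertical trajectories in the metric $|\Phi|^{1/2}$. Then $\int\varrho|\Phi|\geq\int|\Phi|$. In the first case this holds because almost every vertical trajectory is a crosscut of $f(U)$ and is the shortest path between its ends. In the second case $\Phi$ is integrable, and this is the averaging step in Teichm\"uller's uniqueness theorem. Both arguments need only that the homeomorphism $\xi$ be absolutely continuous on almost every trajectory. Finally $\varrho^2|\Phi|=D|\Phi(\xi)|J(w,\xi)$ and $\int|\Phi(\xi)|J(w,\xi)\leq\int|\Phi|$. The Cauchy-Schwarz inequality gives $\int D|\Phi|\geq\int|\Phi|$. \epf

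Thus the locally extremal mappings are exactly the quasiconformal solutions of (\ref{IV}). It remains to prove (\ref{main}) and existence.

\subsection{Trajectories and boundary values}
By a {\em foliation} $u$ we mean $\Re\int\sqrt\Psi$, for a holomorphic $\Psi\not\equiv0$ on $\ID$, composed with a quasiconformal diffeomorphism of $\ID$. Away from the zeros, $u$ is locally defined up to sign and an additive constant. Its {\em leaves} are its level curves, and a leaf is {\em regular} if it does not end at a zero. A {\em transversal} is a compact arc of a leaf of the conjugate foliation, given by $\Im\int\sqrt\Psi$. The {\em height} of a path is $\int|du|$, and $d_u(E,E')$ is the infimum of the heights of paths from $E$ to $E'$. We use these standard facts about trajectories in a simply connected domain \cite{St}.
\begin{itemize}
\item A regular leaf is a properly embedded line, so it divides $\ID$ into two sides.
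\item A transversal meets each leaf at most once, and all but countably many of its points lie on regular leaves.
\item A path which meets every regular leaf crossing the interior of a transversal has at least the height of that transversal.
\end{itemize}
All gradients, Hessians, distances and half-planes below are hyperbolic. We call $u$ {\em $\Lambda$-elliptic} if $N(u):=\sup|\nabla u|$ is finite and, at each point other than a zero, ${\rm tr}(M\nabla^2u)=0$ for some symmetric $M$ with $I\leq M\leq\Lambda I$. Put $\alpha=1/(2\Lambda)$.

\begin{lemma}\label{barrier}
There is $t_0=t_0(\Lambda)$ with the following property. Let $\ell$ be a regular leaf of a $\Lambda$-elliptic foliation $u$, and let $\Pi$ be an open half-plane. Suppose that $z$ lies in a component $V\Subset\ID$ of $\Pi\setminus\ell$, at distance $t\geq t_0$ from $\partial\Pi$. Then
\[
d_u(z,\ell)\leq N(u)e^{-\alpha t/2}.
\]
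\end{lemma}
\pf We may assume $N(u)=1$, so that $v=d_u(\cdot,\ell)$ is $1$-Lipschitz.

We first describe $v$ in a small coordinate rectangle which misses $\ell$ and the zeros. There $v=\omega(u)$ with $\omega$ $1$-Lipschitz. Suppose $\ell$ lies on the lower side of the regular leaf at level $s$. A path from $\ell$ to a level $s'>s$ meets that leaf, and afterwards all the regular leaves in between. So $\omega(s')=\omega(s)+s'-s$. The corresponding statement holds for the upper side. Hence $\omega(s)=|s-s_0|+{\rm const}$, where $s_0$ may be an end of the range. In particular, at every point of $V$ other than a zero, some branch of $u$ touches $v$ from below.

Pass to the upper half-plane, with $\Pi=\{\Re\zeta>0\}$ and $|z|=1$. For $\zeta=re^{i\vartheta}$ put
\[
B(\zeta)=(\Im\zeta)^\alpha+(\Im(-1/\zeta))^\alpha=2\sin^\alpha\vartheta\,\cosh(\alpha\log r).
\]
The Hessian of each summand has eigenvalues $\alpha^2$ and $-\alpha$ times that summand. So ${\rm tr}(M\nabla^2B)<0$ whenever $I\leq M\leq\Lambda I$. Also $\nabla B\neq0$ in $\Pi$.

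Let $c=v(i)+1/\alpha$. On $\partial\Pi$ we have $v\leq v(i)+|\log r|\leq cB$, and $v=0$ on $\ell$. Suppose $v-cB$ had a maximum at a point of $V$. That point is not a zero, since at a zero $v$ is differentiable with vanishing gradient. So $u-cB$ has a local maximum there for some branch $u$, and $0={\rm tr}(M\nabla^2u)\leq c\,{\rm tr}(M\nabla^2B)<0$. This contradiction shows that $v\leq cB$ in $V$. At $z$ we have $\sin\vartheta=1/\cosh t$, and $v(i)\leq v(z)+t$. Therefore
\[
v(z)\leq2\big(v(z)+t+1/\alpha\big)(\cosh t)^{-\alpha},
\]
and the lemma follows for large $t$. \epf

\begin{lemma}\label{land}
For a $\Lambda$-elliptic foliation, all but countably many of the regular leaves crossing a given transversal converge to a point of $\IS$ in each direction.
\end{lemma}
\pf If an end of $\ell$ does not converge, it crosses some sector of $\ID$ infinitely often while tending to $\IS$. Let $\Pi$ be a half-plane in this sector, and let $I_\ell$ be its open ideal arc. Every component of $\Pi\setminus\ell$ is relatively compact. By Lemma \ref{barrier}, $d_u(z,\ell)\to0$ as $z$ tends to any point of $I_\ell$. Distinct leaves crossing one transversal have $d_u(\ell,\ell')>0$, so their arcs are disjoint. There are only countably many such arcs. \epf

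The next lemma is the main step. It compares the measure of the leaves separating two boundary arcs on the two sides of a mapping. This quantity underlies Thurston's norm on measured laminations \cite{Th}; see \cite{HS} for its use with integrable quadratic differentials.

\begin{lemma}\label{compare}
Let $F$ be a quasiconformal diffeomorphism of $\ID$ whose boundary values have a $K_0$-quasiconformal extension. Suppose that $u$ and $u'=u\circ F^{-1}$ are both $\Lambda$-elliptic, and that $u$ has a transversal $\beta$ of length at most $1$ and height at least $cN(u)$. Then
\[
N(u)\leq C(\Lambda,c)\,K_0\,N(u').
\]
\end{lemma}
\pf By Lemma \ref{land}, choose regular leaves $\ell_1,\ell_2$ with convergent ends which cut $\beta$ into three arcs, each of height at least $cN(u)/4$. Let $\Omega_j$ be the side of $\ell_j$ not containing the other leaf, let $z_j\in\Omega_j$ be the end of $\beta$, and let $I_j=\overline{\Omega_j}\cap\IS$. Then $d_u(z_j,\ell_j)$ and $d_u(\Omega_1,\Omega_2)$ are at least $cN(u)/4$.

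Fix $t_1\geq t_0$ with $e^{-\alpha t_1/2}<c/4$. Suppose $I_j$ subtended a sufficiently small angle at $z_j$. Then $z_j$ would lie at depth $t_1$ in a half-plane $\Pi$ whose closure misses $I_j$. As $\Omega_j\cap\Pi\Subset\ID$, this contradicts Lemma \ref{barrier}. So both angles are bounded below in terms of $\Lambda$ and $c$. In particular each $\ell_j$ has distinct endpoints, for otherwise $I_1$ or $I_2$ would be a point.

Let $J_j$ be the closed middle third of $I_j$ as seen from $z_j$. These arcs are disjoint, and the half-planes over them are at distance at most $C$ from each other. For two disjoint arcs whose half-planes are at distance $d$, the extremal distance between the arcs lies between $d/\pi$ and $(d+\log16)/\pi$. By quasi-invariance of extremal distance, the half-planes $\Pi_j$ over $F(J_j)$ are at distance at most $CK_0$.

Take $w_j\in\Pi_j$ at depth $t_0$ on the common perpendicular. Since $J_j$ lies in the interior of $I_j$, the set $\Pi_j\setminus F(\Omega_j)$ is relatively compact. So either $w_j\in\overline{F(\Omega_j)}$, or Lemma \ref{barrier} applies to $w_j$ and $F(\ell_j)$. In both cases $d_{u'}(w_j,F(\Omega_j))\leq N(u')$. Hence
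\[
\tfrac14cN(u)\leq d_{u'}\big(F(\Omega_1),F(\Omega_2)\big)\leq(CK_0+2t_0+2)N(u').
\]
\epf

\subsection{The distortion estimate}
Let $f$ be locally extremal. If $\Phi\equiv0$ then $f$ is conformal. Otherwise write $x+iy=\int\sqrt\Phi\,dw$. The foliations $x$ and $y$ are harmonic, with $N(x)=N(y)=\sup(|\Phi|/\eta)^{1/2}<\infty$. Put $X=x\circ f$ and $Y=y\circ f$.

With $k=|\mu_h|$, equation (\ref{Hopf}) shows that $h$ pulls the hyperbolic metric back to
\[
\frac{(1+k)^2dx^2+(1-k)^2dy^2}{k\,\mA'(\IK)} .
\]
So $\nabla X$ and $\nabla Y$ are orthogonal, and
\begin{equation}\label{grad}
|\nabla X|^2=\tfrac12m(\tau)e^{-\tau},\qquad|\nabla Y|^2=\tfrac12m(\tau)e^{\tau}.
\end{equation}
By (\ref{kappa}) both are increasing functions of $\tau$. Consequently
\begin{equation}\label{ratio}
K(f)=N(Y)/N(X).
\end{equation}
Since $dY=e^\tau{*dX}$, we have ${\rm div}(e^\tau\nabla X)={\rm div}(e^{-\tau}\nabla Y)=0$. From (\ref{grad}),
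\[
\nabla\tau=\frac{2a}{1-a}\nabla\log|\nabla X|=\frac{2a}{1+a}\nabla\log|\nabla Y| .
\]
Let $e_1,e_2$ be unit vectors along $\nabla X,\nabla Y$. Expanding the divergences shows that $u=X$ and $u=Y$ both satisfy
\[
(1+a)\nabla^2u(e_1,e_1)+(1-a)\nabla^2u(e_2,e_2)=0 .
\]
Thus all four foliations are $\Lambda$-elliptic, with $\Lambda=(1+\kappa)/(1-\kappa)$.

By Lemma \ref{reg} there is a disk, of radius $r\leq1$ depending only on $\min\{\delta,1\}$, on which $|S|\geq\frac12\sup|S|$. There $e^\tau\geq\frac12K(f)$ by (\ref{kappa}), and so $|\nabla Y|\geq\frac12N(Y)$. The gradient line of $Y$ of length $r$ from the centre is a transversal of height at least $rN(Y)/2$. In the same way, Cauchy's estimates for $\Phi$ give such a transversal for $x$. We apply Lemma \ref{compare} to $Y$ with $F=f$, and to $x$ with $F=h$:
\[
N(Y)\leq CK_0N(y)=CK_0N(x)\leq C^2K_0^2N(X).
\]
With (\ref{ratio}) this proves (\ref{main}).

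\subsection{Existence}
Let $F^\mu$ be the quasiconformal self-map of $\ID$ with coefficient $\mu$ which fixes $1,i,-1$. By \cite{DE} we may assume that $f_0=F^\mu|\IS$, where $\mu$ descends to $R=\ID/\Gamma$. We need a locally extremal extension whose coefficient also descends to $R$. The estimate (\ref{main}) and the compactness noted after Lemma \ref{reg} give the following.
\begin{itemize}
\item[$(*)$] Suppose $\|\mu_n\|_\infty\leq k<1$ and $\mu_n\to\mu$ almost everywhere. If $f_n$ are locally extremal extensions of $F^{\mu_n}|\IS$, then a subsequence converges smoothly on compact sets to a locally extremal extension of $F^\mu|\IS$.
\end{itemize}
So we may assume that $\mu$ is smooth, with compact support in $R$.

\medskip

Suppose first that $R$ is closed; for $t^p$ and $e^{pt}$ this case is in \cite{MY2,MY3}. Let $R_t$ be $R$ with the conformal structure of $t\mu$. Consider the set of $t\in[0,1]$ for which some diffeomorphism $f:R\to R_t$, homotopic to the identity, is a critical point of $\mE_R$. This set contains $0$ and is closed by $(*)$.

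To see that it is open, apply (\ref{RS}) with $\xi$ the flow of a vector field $v$ on $R_t$. The second variation at $f$ is at least $c\|\overline\partial v\|_2^2$. This is at least $c'\|v\|_{W^{1,2}}^2$, as $R_t$ has no nonzero holomorphic vector fields. So the linearised Euler-Lagrange system is strongly elliptic and is an isomorphism $C^{2,\theta}\to C^\theta$. The implicit function theorem gives critical diffeomorphisms for nearby $t$, and they are smooth by Lemma \ref{reg}. Thus there is a solution at $t=1$. It is unique by (\ref{RS}).

The same conclusion holds for a cocompact group with torsion. Indeed, we solve the problem for a torsion-free normal subgroup of finite index, and uniqueness makes the solution automorphic for the whole group.

\medskip

Now let $R$ be noncompact, and let $\Omega\Subset R$ be a smoothly bounded domain containing the support of $\mu$. Embed $\Omega$ conformally in a closed surface $\Sigma$ of genus at least two, and extend $\mu$ by zero. Choose increasing finite sets $E_n\subset\Sigma\setminus\Omega$ whose union is dense in $\Sigma\setminus\Omega$. Let $\pi_n:\ID\to\Sigma$ be the universal covering branched to order $n$ over $E_n$, and let $\pi_\Omega$, $\pi_R$ be the universal coverings of $\Omega$, $R$. We normalise them all to send $0$ to one point of $\Omega$, with positive derivative in a fixed chart.

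We claim that $\pi_n\to\pi_\Omega$. The $\pi_n$ form a normal family, and $\pi_n'(0)\geq\pi_\Omega'(0)$ because $\pi_\Omega$ lifts through $\pi_n$. So any limit is nonconstant. It omits $\bigcup E_n$ by Hurwitz's theorem, and being open it maps into $\Omega$. By the Schwarz lemma it equals $\pi_\Omega$.

The deck group of $\pi_n$ is cocompact, so there is an automorphic solution $f_n$ for $\pi_n^*\mu$. By $(*)$ a subsequence converges to a solution $f_\Omega$ for $\pi_\Omega^*\mu$. Each local branch of $\pi_\Omega^{-1}\circ\pi_\Omega$ is a limit of branches of $\pi_n^{-1}\circ\pi_n$, so the coefficient of $f_\Omega$ descends to $\Omega$. Finally let $\Omega$ exhaust $R$. Then $\pi_\Omega\to\pi_R$ by the Schwarz lemma, and the same passage to the limit completes the proof of Theorem \ref{T1}. \epf

\section{Proof of Theorem \ref{T2}.}
For large $\delta$ we shall construct solutions whose Beltrami coefficients are close to $k\overline\phi/|\phi|$, with $\phi$ holomorphic. This expression does not change when $\phi$ is multiplied by a positive constant. We find a surface on which the resulting lack of uniqueness survives perturbation.

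\subsection{Reduction to a linear problem}
For $R=\ID/\Gamma$ let $Q^1(R)$ be the space of integrable holomorphic quadratic differentials, and $Q^\infty(R)$ the space of those with $\|\phi\|=\sup|\phi|/\eta<\infty$. Let $\|v\|_*$ be the supremum of the $L^2(d\sigma)$ norms of $v$ over hyperbolic disks of radius $1$ in $\ID$.

\begin{lemma}\label{param}
If $\delta$ exceeds an absolute constant, there is an injective map $\phi\mapsto S[\phi]$ from $Q^\infty(R)$ to the bounded solutions of (\ref{IV}) on $R$, with
\[
\|S[\phi]-\phi/\eta\|_*\leq C\kappa\|\phi\|,\qquad\|S[\phi]\|_\infty\leq C\|\phi\|
\]
for an absolute $C$. On bounded sets this map is continuous for locally uniform convergence.
\end{lemma}
\pf For real $v$ put $u=(\Delta-2)^{-1}v$, where $\Delta=4\eta^{-1}\partial\overline\partial$, and
\[
\mathcal Lv=4\eta^{-1}\big(u_{zz}-(\log\eta)_zu_z\big).
\]
Since $(\log\eta)_{z\zbar}=\eta/2$, we have $(\eta\mathcal Lv)_\zbar=\eta(\Delta u-2u)_z=\eta v_z$. The operator $(2-\Delta)^{-1}$ is convolution with a positive radial kernel of mass $\frac12$. It commutes with averaging over unit disks, so Jensen's inequality gives $\|u\|_*\leq\frac12\|v\|_*$. Interior $W^{2,2}$ estimates then give $\|\mathcal Lv\|_*\leq C\|v\|_*$.

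For small $\kappa$ the contraction principle gives a unique solution, with $\|S\|_*<\infty$, of
\begin{equation}\label{fix}
S=\phi/\eta+\mathcal L(b(S)).
\end{equation}
It satisfies (\ref{IV}) and the first estimate, and it determines $\phi$. Lemma \ref{reg} gives the second estimate. The construction is M\"obius invariant, so $\eta S$ descends to $R$. If $\phi_n\to\phi$ boundedly and locally uniformly, then the $S[\phi_n]$ are precompact by Lemma \ref{reg}. Every limit satisfies (\ref{fix}) by dominated convergence, which proves continuity. \epf

We recall some standard facts \cite{GL,Le}. For a Beltrami differential $\nu$ on $R$ put
\[
\mathcal P\nu(z)=\frac{12}{\pi}\int_\ID\frac{\overline{\nu(\zeta)}}{(1-z\overline\zeta)^4}\,|d\zeta|^2 .
\]
By M\"obius invariance, $\|\mathcal P\nu\|$ is at most a constant times the supremum of $\int|\nu|\,d\sigma$ over unit disks. The pairing $\Re\int_R\psi\overline\phi/\eta$ identifies $Q^\infty(R)$ with the real dual of $Q^1(R)$, and $\mathcal P\nu$ represents the functional $\psi\mapsto\Re\int_R\psi\nu$. The Bers map $\mu\mapsto\mathcal B(\mu)\in Q^\infty(R)$, suitably normalised, satisfies
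\[
\|\mathcal B(\mu)-\mathcal P\mu\|\leq C\|\mu\|_\infty^2\qquad\mbox{for }\|\mu\|_\infty\leq\tfrac12 .
\]
On this ball it takes almost everywhere convergence to locally uniform convergence. Finally, $\mathcal B(\mu)$ determines $F^\mu|\IS$.

Write $\nu_\phi=\overline\phi/|\phi|$. The derivative of $\phi\mapsto\mathcal P\nu_\phi$ at $\phi_0$ is formally the real linear operator
\[
T\phi=\mathcal P\big(-i\,\nu_{\phi_0}\Im(\phi/\phi_0)\big).
\]
As a functional on $Q^1(R)$ it is
\begin{equation}\label{form}
\langle T\phi,\psi\rangle=\int_R\Im\frac{\phi}{\phi_0}\,\Im\frac{\psi}{\phi_0}\,|\phi_0| .
\end{equation}
Clearly $T\phi_0=0$.

\begin{lemma}\label{onto}
There are a surface $R$ and $\phi_0\in Q^\infty(R)$ such that the integrals of $(\eta/|\phi_0|)^{3/2}d\sigma$ over unit disks are uniformly bounded, and $T$ maps $Q^\infty(R)$ onto itself.
\end{lemma}

We first deduce Theorem \ref{T2}. Fix $z_0$ with $\phi_0(z_0)\neq0$, and let
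\[
V_r=\{\phi\in Q^\infty(R):\ \|\phi\|\leq r,\ \Re\big(\phi(z_0)/\phi_0(z_0)\big)=0\}.
\]
Since $T$ is onto and $T\phi_0=0$, there is $c>0$ such that $T(V_r)$ contains the closed ball of radius $cr$. For $\zeta\neq-1$ we have $\big|(1+\overline\zeta)/|1+\zeta|-1+i\Im\zeta\big|\leq C|\zeta|^{3/2}$. So we can fix $r$ with
\[
\|\mathcal P\nu_{\phi_0+\phi}-\mathcal P\nu_{\phi_0}-T\phi\|\leq Cr^{3/2}\leq cr/2,\qquad\phi\in V_r .
\]
We also take $r$ so small that the supremum of $|\phi_0+\phi|/\eta$ on each unit disk is uniformly bounded below. By normal families, the area of $\{|\phi_0+\phi|<\epsilon\eta\}$ in a unit disk then tends to $0$ with $\epsilon$, uniformly in the disk and in $\phi\in V_r$.

Let $k>0$ be small and put $\tau_k=\log\frac{1+k}{1-k}$. For $t\in[1,2]$ and $\phi\in V_r$, let $\mu_{t,\phi}$ be the Beltrami coefficient corresponding to
\[
S=S\big[t\,m(\tau_k)(\phi_0+\phi)\big].
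\]
Then $F^{\mu_{t,\phi}}$ is locally extremal. By (\ref{kappa}),
\[
|\tau-\tau_k|\leq\kappa\,\big|\log\big(|S|/m(\tau_k)\big)\big| ,
\]
and $\tau$ increases with $|S|$. Let $\delta\to\infty$ with $k$ fixed. The second estimate of Lemma \ref{param} gives $\|\mu_{t,\phi}\|_\infty\leq k+o(1)$. The first estimate and the area bound above give $\|\mu_{t,\phi}-k\nu_{\phi_0+\phi}\|_*\to0$. Both statements are uniform in $t$, $\phi$ and $\mA$. Hence
\[
\mathcal N_t(\phi):=k^{-1}\big(\mathcal B(\mu_{t,\phi})-\mathcal B(k\nu_{\phi_0})\big)
\]
satisfies $\|\mathcal N_t(\phi)-T\phi\|\leq cr/2+Ck+o(1)$. Choose $k$, with $e^{\tau_k}<K$, and then $\delta_0$, so that this is at most $cr$ for $\delta\geq\delta_0$.

For locally uniform convergence the convex set $V_r$ is compact, and $T$ and $\mathcal N_t$ are continuous on it. The correspondence
\[
\phi\mapsto\{\phi'\in V_r:\ T\phi'=T\phi-\mathcal N_t(\phi)\}
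\]
has nonempty convex values and closed graph. By the Kakutani-Fan theorem \cite{Fan} it has a fixed point $\phi_t$, and then $\mathcal N_t(\phi_t)=0$. So for each $t\in[1,2]$ we have a locally extremal extension of $f_0=F^{k\nu_{\phi_0}}|\IS$. This extension determines $t(\phi_0+\phi_t)$, whose value at $z_0$ determines $t$. The extensions are therefore distinct. \epf

\subsection{Proof of Lemma \ref{onto}}
We join three-holed spheres by long cylinders, following an infinite tree. In the limit $T$ reduces to the operator of an electrical network. Some of the conductances are negative, and this is what allows the operator to be onto.

\medskip
\noindent{\bf Step 1. The three-punctured sphere.} For $c\in\IC^3$ let
\[
q[c]=\frac{c_0z+c_1(1-z)+c_2z(z-1)}{z^2(z-1)^2}\,dz^2 .
\]
This is the unique differential with at most double poles at $1,0,\infty$, no other poles, and leading coefficients $c_0,c_1,c_2$ there. Take {\em sizes} $a_0,a_1,a_2>0$, none the sum of the other two, and put $A_j=a_j^2$ and $q=q[A]$. The numerator $\mathsf p$ of $q$ has discriminant
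\[
\mathsf d=\big(A_0-(a_1+a_2)^2\big)\big(A_0-(a_1-a_2)^2\big)\neq0,
\]
so $q$ has two simple zeros. For $P\in\IR^3$ write $AP=(A_jP_j)$. We claim that
\begin{equation}\label{H}
H(P,P'):=\int_\IC\Im\frac{q[AP]}{q}\,\Im\frac{q[AP']}{q}\,|q|=\sum_{i<j}c_{ij}(P_i-P_j)(P'_i-P'_j),
\end{equation}
where
\begin{equation}\label{cond}
c_{12}=\frac\pi2\,a_1a_2\log\left|\frac{(a_1+a_2)^2-a_0^2}{(a_1-a_2)^2-a_0^2}\right|
\end{equation}
and the other $c_{ij}$ are obtained by permuting indices. (This is a differentiated form of Kolbina's classical formula for three non-overlapping domains.) Since $H$ is symmetric and annihilates constants, it suffices to show that $H(e_2,e_1)=-c_{12}$ for the standard basis vectors.

The double cover defined by $\sqrt{\mathsf p}$ is a sphere. On it $\sqrt q=\sqrt{\mathsf p}\,dz/(z(z-1))$, and the form $q[AP]/\sqrt q$ has only simple poles, with real residues. So $u_P=\Re\int q[AP]/\sqrt q$ is single valued, and we normalise it to be odd under the deck involution. The only critical points of $x=u_{(1,1,1)}$ are the branch points, where $x=0$. Hence $\{x>0\}$ consists of three half-cylinders $Z_j$, with coordinates $x>0$ and $y$ modulo $2\pi a_j$, in which $\sqrt q=dx+i\,dy$. Together they cover almost all of the original sphere exactly once.

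On $Z_j$ we have $\Im(q[AP]/q)=-\partial_yu_P$, and $u_P-P_jx$ is bounded and harmonic. For two such functions, Fourier expansion shows that the integral of the product of the $y$-derivatives is half the Dirichlet product. By Green's formula,
\[
H(P,P')=-\frac12\sum_j\int_{\partial Z_j}u_P\,(\partial_xu_{P'}-P_j')\,|dy| .
\]
The function $u_P\,\partial_xu_{P'}$ is odd, so its integral over $\{x=0\}$ vanishes. By the mean value property, $H(e_2,e_1)$ is therefore $\pi a_1$ times the value of $u_{e_2}$ at the end of $Z_1$. That end is the point $z=0$, $\sqrt{\mathsf p}=a_1$. Substituting it in
\[
u_{e_2}=\Re\int\frac{A_2\,dz}{\sqrt{\mathsf p}}=a_2\log\frac{|\mathsf p'+2a_2\sqrt{\mathsf p}|}{|\mathsf d|^{1/2}}
\]
gives (\ref{cond}).

\medskip
\noindent{\bf Step 2. The network.} Consider a trivalent tree with a size $a_e$ and a real number $P_e$ on each edge. At each vertex define the currents $I_j=H(P,e_j)=\sum_{i\neq j}c_{ij}(P_j-P_i)$, which sum to zero. Let $(\mathcal CP)_e$ be the sum of the two currents assigned to $e$ by its ends. We construct a tree, with finitely many sizes, for which $\mathcal C:\ell^\infty\to\ell^\infty$ is onto.

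We solve $\mathcal CP=g$ by working outwards. The {\em state} of an edge is the pair $(P,I)$, where $I$ is the current required at its outer end. At a vertex with incoming state $(P_0,I_0)$ we choose $P_1,P_2$ to produce the current $I_0$. The outgoing states are then $(P_j,g_j-I_j)$. For the moment let $g=0$.

First take a vertex with sizes $(s,1,1+t)$, where $0<s<t<\frac14$. As $s\to0$, (\ref{cond}) gives
\[
c_{01}\sim-\frac{2\pi s^2}{A_2-1},\qquad c_{02}\sim\frac{2\pi s^2A_2}{A_2-1},\qquad c_{12}\to\pi(1+t)\log\frac{2+t}{t}.
\]
For the incoming state $(1,0)$ choose $P_1=0$ and $P_2=1+c_{01}/c_{02}$. Then $P_2\to1-(1+t)^{-2}$, and $I_2=-I_1=c_{01}+c_{12}P_2$ has a limit of order $t\log(1/t)$. Fix $t$, and then $s$, so that $|P_2|$ and $|I_1|$ are at most $\frac1{10}$. For the incoming state $(0,1)$ choose $P_1=0$ and $P_2=-1/c_{02}$. Extend these choices linearly.

Next take a vertex with sizes $(a,a',a')$. Here $c_{01}=c_{02}=\frac\pi2aa'\log\big|\frac{a+2a'}{a-2a'}\big|>0$. Choosing $P_1=P_2$ turns the state $(P,I)$ into two copies of $(P-I/(2c_{01}),I/2)$.

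A {\em block} consists of one vertex of the first kind, followed on each outgoing edge by $n$ generations of vertices of the second kind. Their outgoing sizes are $1$, except in the last generation, where they are $s$. Before the last generation $c_{01}>1$. So for large $n$ the $n$ generations turn $(P,I)$ into $(P-\varrho I,2^{-n}I)$ with $0<\varrho\leq2$. The outgoing states of a block therefore satisfy
\[
\begin{array}{lll}
|P|\leq\frac3{10},&|I|\leq2^{-n}&\mbox{for the incoming state }(1,0),\\[2pt]
|P|\leq M,&|I|\leq2^{-n}M&\mbox{for the incoming state }(0,1),
\end{array}
\]
with $M$ independent of $n$. Fix $n$ large. In the norm $|P|+4M|I|$ each outgoing state is then at most half the incoming state. For general $g$ the same linear rules add at most $C\|g\|_\infty$.

Start with one edge $e$ of size $s$, attach a block at each end, and continue to attach blocks to all free edges. Beginning with the state $(0,g_e/2)$ in both directions, we obtain a bounded solution of $\mathcal CP=g$ for every bounded $g$.

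\medskip
\noindent{\bf Step 3. The surface.} For each vertex $v$ take a sphere, with coordinates $z_0=4(z-1)/z$, $z_1=4z$, $z_2=4/(1-z)$ at its three marked points. Remove the disks $|z_j|\leq\epsilon^2$. For each edge, identify the two corresponding annuli $\epsilon^2<|\zeta|,|\zeta'|<1$ by $\zeta\zeta'=\epsilon^2$. The resulting surface $R$ is the union of the pieces $R_v=\{|z_j|\geq\epsilon\mbox{ for all }j\}$.

Fix a conformal metric $\rho$ on the punctured sphere which equals $|dz_j/z_j|$ where $|z_j|\leq1$ and is invariant under the cyclic symmetry. It descends to $R$, and its conformal isometries act transitively on the pieces. So for fixed $\epsilon$ it is comparable to the hyperbolic metric.

On the annulus of an edge $e$, a holomorphic differential has the form
\[
\phi=\big(c_e+G(\zeta)+G^*(\zeta')\big)\,d\zeta^2/\zeta^2,
\]
where $G$, $G^*$ are bounded and holomorphic in $\ID$ and vanish at $0$. Subtracting the three singular parts on the sphere of $v$ leaves a rational differential, so there
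\begin{equation}\label{plumb}
\phi=q[c^v]+\sum_jG_j^*(\epsilon^2/z_j)\,dz_j^2/z_j^2 .
\end{equation}
Here $c^v$ lists the coefficients of the edges at $v$. Conversely, the expressions (\ref{plumb}) define a differential on $R$ exactly when their regular parts are the given functions. For the family $\mathbf G$ of all the functions $G$, $G^*$, this is a linear system $\mathbf G=L_1c+L_2\mathbf G$ which couples only neighbouring edges. Use the supremum norm for each function, and either the $\ell^1$ or the $\ell^\infty$ norm over the tree. Then $\|L_1\|\leq C$, and $\|L_2\|\leq C\epsilon^2$ by the Schwarz lemma.

For small $\epsilon$ it follows that $\phi\mapsto c$ identifies $Q^\infty(R)$ with $\ell^\infty$ and $Q^1(R)$ with $\ell^1$, and that $\|\mathbf G\|\leq C\|c\|$ with $C$ independent of $\epsilon$. Moreover
\begin{equation}\label{err}
|\phi-q[c^v]|\leq C\epsilon\,\rho^2\max_j\|G_j^*\|_\infty\qquad\mbox{on }R_v .
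\end{equation}
Let $\phi_0$ have coefficients $A_e=a_e^2$. Only finitely many $q[A^v]$ occur, and their zeros are simple. By (\ref{err}), $\phi_0$ has two zeros in each piece, and $|\phi_0|/\rho^2$ is at least a constant times the smaller of $1$ and the distance to the zeros. This gives the integrability claimed in the lemma.

Put $L=\log(1/\epsilon)$. Write the coefficients of $\phi\in Q^\infty(R)$ as $A_e(P_e+iW_e/\sqrt L)$, with $P,W$ real, and put $n_v=|P^v|+|W^v|+\max_j\|G_j^*\|_\infty$. Define $P',W',n_v'$ in the same way for $\psi\in Q^1(R)$. We claim that, uniformly as $\epsilon\to0$,
\begin{equation}\label{limit}
\int_{R_v}\Im\frac\phi{\phi_0}\,\Im\frac\psi{\phi_0}\,|\phi_0|=H_v(P,P')+2\pi\sum_{e\ni v}A_eW_eW_e'+o(1)\,n_vn_v' .
\end{equation}
Indeed, fix a small $r_0$. On $\epsilon\leq|z_j|\leq r_0$, (\ref{err}) gives
\[
|\phi_0|=A_e\big(1+O(|z_j|)\big)\rho^2,\qquad\Im(\phi/\phi_0)=W_e/\sqrt L+O(n_v|z_j|).
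\]
So this annulus contributes $2\pi A_eW_eW_e'+\big(O(r_0^2)+o(1)\big)n_vn_v'$. On the rest of $R_v$, normalise $n_v=n_v'=1$. The integrand differs from that of (\ref{H}) by $o(1)$ away from the zeros, and it is uniformly integrable near them because they are simple. Letting $\epsilon\to0$ and then $r_0\to0$ proves (\ref{limit}).

Now sum (\ref{limit}) over $v$, using $\sup n_v\leq C\|(P,W)\|_\infty$ and $\sum n_v'\leq C\|(P',W')\|_1$. By (\ref{form}), in these coordinates $T$ converges in operator norm to
\[
(P,W)\mapsto(\mathcal CP,\,4\pi AW)
\]
on $\ell^\infty\times\ell^\infty$. This operator is onto by Step 2. Surjective operators form an open set, so $T$ is onto for small $\epsilon$. \epf

\section{Applications}
\subsection{Mappings between surfaces of finite area}
Suppose that $\ID/\Gamma$ has finite area. By Lemma \ref{min}, the automorphic mapping of Theorem \ref{T1} is the unique minimiser among homeomorphisms of finite distortion in its homotopy class. So the $L^p$ and exponential minimisers of \cite{MY2,MY3} are quasiconformal also when the surfaces have punctures. For $p>1$ this answers the question left open after \cite[Theorem 1]{MY3}. Their maximal dilatations are bounded independently of $p\geq2$.

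\subsection{The Teichm\"uller metric; proof of Theorem \ref{T3}}
Theorem \ref{T1} with $\mA(t)=t^2$ gives $K_\Gamma\leq CK_0^2$. As $\Gamma$ is arbitrary, the Teichm\"uller distance $d_\Gamma$ and the distance $d$ of universal Teichm\"uller space satisfy
\[
d\leq d_\Gamma\leq2d+C
\]
on the Teichm\"uller space of $\Gamma$, with an absolute constant.

Now let $\varphi$ be the lifted pseudo-Anosov map, with boundary values $f_0$. The inequality $K_\Gamma(f_0^n)\geq\lambda^{2n}$ is due to Bers \cite{Be}, and the lower bound for $K_0(f_0^n)$ follows. It remains to prove the upper bound. Constants may now depend on $\Gamma$ and $\varphi$.

Let $\varphi_*(\gamma)=\varphi\gamma\varphi^{-1}$. The group $G=\Gamma\rtimes_{\varphi_*}\mathbb Z$ is the fundamental group of a closed hyperbolic three-manifold, by Thurston's theorem \cite{Ot}. So it has the rapid decay property \cite{Jo}: if $E\subset G$ lies in the ball of radius $r$ for a word metric, then convolution with the indicator function of $E$ has norm at most $C(1+r)^C|E|^{1/2}$ on $\ell^2(G)$.

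Let $\mathcal D$ be the closed Dirichlet polygon of $\Gamma$ about $0$. Let $E_n$ be the set of $\gamma\in\Gamma$ for which $\gamma\mathcal D$ meets one of the geodesic segments $[0,\varphi_*^n(s)0]$, where $s$ runs over the elements with $s\mathcal D\cap\mathcal D\neq\emptyset$. The map $\varphi$ is $\lambda$-Lipschitz in its singular flat metric, which is quasi-isometric to the hyperbolic metric. So these segments have length at most $C\lambda^n$, and $|E_n|\leq C\lambda^n$.

By stability of quasigeodesics, each segment at stage $n+1$ lies within a bounded distance of the $\varphi$-image of the segment at stage $n$. Hence $E_{n+1}\subset\varphi_*(E_n)E'$ for a fixed finite set $E'$. In $G$ the automorphism $\varphi_*$ is conjugation by a generator, so $E_n$ lies in the ball of radius $Cn$. Therefore, for $e\in\ell^2(\Gamma)$,
\begin{equation}\label{RD}
\sum_\gamma|e'_\gamma|^2\leq Cn^C\lambda^n\sum_\gamma|e_\gamma|^2,\qquad\mbox{where}\quad e'_\gamma=\sum_{\omega\in E_n}e_{\varphi_*^n(\gamma)\omega}.
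\end{equation}

For a finite $Z\subset\IS$, let $K_Z$ be the least maximal dilatation of a self-map of $\ID$ which agrees with $f_0^n$ on $Z$. By compactness $K_0(f_0^n)=\sup_ZK_Z$. Suppose $K_Z>1$. By Teichm\"uller's theorem for polygons \cite{RS,St}, the extremal map has initial and terminal differentials $\phi,\psi$ of integral norm $1$, and multiplies horizontal lengths by $K_Z^{1/2}$. Almost every horizontal trajectory $\ell$ of $\phi$ joins two components of $\IS\setminus Z$. Its image is a shortest path, in the metric $|\psi|^{1/2}$, between the corresponding arcs.

Put $e_\gamma=\max_{\gamma\mathcal D}(|\psi|/\eta)^{1/2}$. The mean value inequality gives $\sum e_\gamma^2\leq C$. Let $\mathcal D^*$ be the unit neighbourhood of $\mathcal D$, and put
\[
\rho=\eta^{1/2}\sum_\gamma e'_\gamma\,\mathbf 1_{\gamma\mathcal D^*}.
\]
By (\ref{RD}) and bounded overlap, $\int_\ID\rho^2\leq Cn^C\lambda^n$.

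After deleting loops, the polygons met by $\ell$ give a chain $\gamma_i\mathcal D$, $i\in\mathbb Z$, of distinct polygons which tends to the two ends of $\ell$, and in which consecutive polygons touch. Then $\int_\ell\rho\geq\sum_ie'_{\gamma_i}$. The segment from $\varphi_*^n(\gamma_i)0$ to $\varphi_*^n(\gamma_{i+1})0$ has $\psi$-length at most $Ce'_{\gamma_i}$. Together these segments join the images under $f_0^n$ of the ends of $\ell$. Thus
\[
K_Z^{1/2}\int_\ell|\phi|^{1/2}\leq C\int_\ell\rho .
\]
Integrating over the trajectories and using the Cauchy-Schwarz inequality gives $K_Z\leq C\int_\ID\rho^2\leq Cn^C\lambda^n$, uniformly in $Z$. This is the upper bound.

Finally, the automorphic locally extremal extension $f$ of $f_0^n$ has $K(f)\geq K_\Gamma(f_0^n)\geq\lambda^{2n}$. So no exponent smaller than $2$ is possible in (\ref{main}). \epf

\begin{thebibliography}{99}
\bibitem{Ah} L.V. Ahlfors, {\em On quasiconformal mappings}, J. Analyse Math. 3 (1954), 1--58.
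\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, {\em Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton, 2009.
\bibitem{AIMO} K. Astala, T. Iwaniec, G. Martin and J. Onninen, {\em Extremal mappings of finite distortion}, Proc. London Math. Soc. 91 (2005), 655--702.
\bibitem{BH} Y. Benoist and D. Hulin, {\em Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017), 895--917.
\bibitem{Be} L. Bers, {\em An extremal problem for quasiconformal mappings and a theorem by Thurston}, Acta Math. 141 (1978), 73--98.
\bibitem{DE} A. Douady and C.J. Earle, {\em Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986), 23--48.
\bibitem{Fan} K. Fan, {\em Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. USA 38 (1952), 121--126.
\bibitem{GL} F.P. Gardiner and N. Lakic, {\em Quasiconformal Teichm\"uller theory}, Amer. Math. Soc., 2000.
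\bibitem{HS} H. Hakobyan and D. \v Sari\'c, {\em Limits of Teichm\"uller geodesics in the universal Teichm\"uller space}, arXiv:1505.06695.
\bibitem{Jo} P. Jolissaint, {\em Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.
\bibitem{Le} O. Lehto, {\em Univalent functions and Teichm\"uller spaces}, Springer, 1987.
\bibitem{LT} P. Li and L.-F. Tam, {\em Uniqueness and regularity of proper harmonic maps II}, Indiana Univ. Math. J. 42 (1993), 591--635.
\bibitem{Ma} V. Markovic, {\em Harmonic maps and the Schoen conjecture}, J. Amer. Math. Soc. 30 (2017), 799--817.
\bibitem{MM} V. Markovi\'c and M. Mateljevi\'c, {\em A new version of the main inequality and the uniqueness of harmonic maps}, J. Anal. Math. 79 (1999), 315--334.
\bibitem{MY1} G. Martin and C. Yao, {\em Extremal mappings of finite distortion and the Radon-Riesz property}, arXiv, May 2021.
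\bibitem{MY2} G. Martin and C. Yao, {\em The exponential Teichm\"uller theory: Ahlfors-Hopf differentials and diffeomorphisms}, arXiv:2410.22667.
\bibitem{MY3} G. Martin and C. Yao, {\em $L^p$-extremal Teichm\"uller mappings between Riemann surfaces are diffeomorphisms}, arXiv:2607.04051.
\bibitem{MY4} G. Martin and C. Yao, {\em Integrable distortion I: Weil-Petersson circle homeomorphisms and the Schoen conjecture}, arXiv:2610.25580.
\bibitem{MY5} G. Martin and C. Yao, {\em Integrable distortion II: the $p$-Weil-Petersson variational problem}, arXiv:2610.34007.
\bibitem{MY6} G. Martin and C. Yao, {\em The $L^p$ Teichm\"uller theory: existence and regularity of critical points}, arXiv:2007.15149.
\bibitem{MY7} G. Martin and C. Yao, {\em On the uniqueness of extremal mappings of finite distortion}, arXiv:2207.05935.
\bibitem{Mc} C. McMullen, {\em Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. 97 (1989), 95--127.
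\bibitem{Ot} J.-P. Otal, {\em Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3}, Ast\'erisque 235, 1996.
\bibitem{RS} E. Reich and K. Strebel, {\em Extremal quasiconformal mappings with given boundary values}, in Contributions to Analysis, Academic Press, 1974, 375--391.
\bibitem{St} K. Strebel, {\em Quadratic differentials}, Springer, 1984.
\bibitem{Th} W.P. Thurston, {\em Earthquakes in two-dimensional hyperbolic geometry}, London Math. Soc. Lecture Note Ser. 112 (1986), 91--112.
\end{thebibliography}
\end{document}
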